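\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,breaklinks]{hyperref}
\usepackage[top=2cm,bottom=2cm,right=2cm,left=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\la}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
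\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[Weil representations in the defining characteristic]{Weil representations of $p$-adic groups in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a finite extension of $\Q_p$, with $p$ odd. We prove that the Weil representation of an unramified unitary group $\mathrm U_m(F)$ has an invariant $p$-adic norm with admissible completion, and that each eigenspace of the center has Gelfand--Kirillov dimension $(m-1)[F:\Q_p]$. For $m=2$ this gives an explicit local construction which attaches to every irreducible two-dimensional mod $p$ Galois representation an admissible representation of $\GL_2(F)$ of dimension $[F:\Q_p]$ with supersingular socle. The completion embeds in a finite sum of copies of completed cohomology. For $[F:\Q_p]$ even we also obtain mod $p$ representations of dimension $m[F:\Q_p]$ in type ${\sf C}_m$. The proofs combine the Stone-von Neumann theorem for finite group schemes with the Fargues--Fontaine curve.
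\end{abstract}
\subjclass{Primary 22E50; Secondary 11F27, 14L05, 20G25.}
\keywords{Weil representation; Stone-von Neumann theorem; $p$-divisible groups; supersingular representations; Gelfand--Kirillov dimension.}
\maketitle

\section{Introduction}
Let $p$ be an odd prime and let $F$ be an extension of $\Q_p$ of degree $d$, with ring of integers $\cO$, prime ideal $\mathfrak p$ and residue field of order $q$. For a reductive group $\mathbf G$ over $\cO$, set
\[
K_n:=\ker\big(\mathbf G(\cO)\to\mathbf G(\cO/\mathfrak p^n)\big).
\]
A smooth representation $\pi$ of $\mathbf G(\cO)$ or $\mathbf G(F)$ is the union of the representations $\pi^{K_n}$ of the finite groups $\mathbf G(\cO/\mathfrak p^n)$, and it is \emph{admissible} if these have finite dimension. If the coefficients have characteristic $p$ and $\dim\pi^{K_n}\asymp q^{rn}$ as $n\to\infty$, then $rd$ is the \emph{Gelfand--Kirillov dimension} of $\pi$. A unitary $p$-adic Banach representation $\Pi$ is admissible if the reduction $\overline\Pi$ of its unit ball is, and its dimension is that of $\overline\Pi$.

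Bardestani, Karimianpour, Mallahi-Karai and Salmasian~\cite{BKMS}, extending the bounds of Landazuri and Seitz~\cite{LS}, showed that a faithful complex representation of an adjoint Chevalley group over $\cO/\mathfrak p^n$ has dimension at least a constant times $q^{rn}$. Here $r=m-1$ in type ${\sf A}_{m-1}$ and $r=m$ in type ${\sf C}_m$. For $F=\Q_p$ and very good $p$, Ardakov and Wadsley~\cite{AW} proved that the same $r$ is a lower bound for the dimension of an infinite-dimensional admissible Banach representation; non-split groups are treated in~\cite{AJ}. Both~\cite{BKMS} and~\cite{AW} raise the question of sharpness, and the example in each is an induced representation of a split group of type ${\sf A}$. Over $\C$, the Weil representation realizes these exponents for unitary and symplectic groups, where parabolic induction gives larger ones. Its usual models depend on an additive character of $F$ and a Haar measure, and neither survives reduction mod $p$.

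The lack of such a construction is already felt for $\GL_2(F)$. Barthel and Livn\'e~\cite{BL} classified its irreducible mod $p$ representations, apart from the \emph{supersingular} ones. For $F=\Q_p$ these were determined by Breuil~\cite{Breuil}, and the $p$-adic Langlands correspondence was constructed by Colmez~\cite{Colmez}. For unramified $F\ne\Q_p$, Breuil and Pa\v sk\=unas~\cite{BP} found many supersingular representations inside injective envelopes, with no control of their size. The representation attached to a Galois representation should have dimension $d$. This is known for many representations obtained from automorphic forms~\cite{BHHMS,Sorgdrager}, but those, like the candidates of~\cite{CEGGPS}, depend on global choices. To our knowledge no local construction of representations of this size with supersingular socle has been given for any $F\neq\Q_p$. We give one for every $F$.

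Here is the idea. We realize a symplectic space over $\Q_p$ as the Tate module of a $p$-divisible group $X$, and we replace the finite Heisenberg groups by finite flat group schemes. The Stone-von Neumann theorem remains true for these, and it provides an integral structure on the Weil representation which is preserved by the quasi-isogenies of $X$. This construction goes back to Mumford and Moret-Bailly~\cite{Mumford,MB}, and Shin~\cite{Shin} used it to define mod $p$ Weil representations of metaplectic group functors. What we add is a finiteness theorem under $p$-adic Lie groups: if $X$ is supersingular, then the dual of the Weil representation is finite free over the Iwasawa algebra of a compact torus. The reason is that the norm form of a quadratic extension stays anisotropic on points with values in arbitrary rings (Proposition~\ref{aniso}).

Let $E/F$ be the unramified quadratic extension, with conjugation $z\mapsto\bar z$ and norm one group $E^1$. Let $L$ be a sufficiently large finite extension of $\Q_p$. A \emph{CM type} is a set $\Sigma$ of embeddings $E\to L$ containing exactly one extension of each embedding of $F$. Let $V$ be a skew-hermitian $E$-space of dimension $m$, with an $\cO_E$-lattice $V_0$ which is self-dual for the alternating form $\Tr_{E/\Q_p}(\,,\,)$. Put $G=\mathrm U(V)$ and $V_\sigma=V\otimes_{E,\sigma}L$. The center of $G$ is $E^1$.

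\begin{theorem}\label{unitary}
For each CM type $\Sigma$, the smooth Weil representation of $G$ has a model $\omega_L$ over $L$ with a $G$-invariant norm whose completion $\Pi_\Sigma$ has the following properties.
\begin{enumerate}
\item[(i)] $\Pi_\Sigma$ is admissible, of Gelfand--Kirillov dimension $md$.
\item[(ii)] For every continuous character $\chi:E^1\to L^\times$, the $\chi$-eigenspace of $\Pi_\Sigma$ is nonzero, of Gelfand--Kirillov dimension $(m-1)d$.
\item[(iii)] $\Pi_\Sigma$ contains $\omega_L\otimes\bigotimes_{\sigma\in\Sigma}\Sym^{k_\sigma}V_\sigma$ for all integers $k_\sigma\ge0$.
\end{enumerate}
\end{theorem}

For $F=\Q_p$, part (ii) attains the bound of~\cite{AW,AJ}, although for $m\ge3$ the group $G$ has no parabolic subgroup of codimension $m-1$.

We normalize class field theory so that the cyclotomic character is $\varepsilon(a)=N_{F/\Q_p}(a)|a|$. Every irreducible continuous representation $\bar\rho:\mathrm{Gal}(\overline F/F)\to\GL_2(\Fb)$ is induced from a character of $E^\times$. The case $m=2$ therefore reaches all of them.

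\begin{theorem}\label{gl2}
The construction of Section~\ref{secgl2} attaches to each irreducible $\bar\rho$ an admissible smooth $\Fb$-representation $\pi(\bar\rho)$ of $\GL_2(F)$, whose isomorphism class depends only on $\bar\rho$, with the following properties.
\begin{enumerate}
\item[(i)] Its central character is $\varepsilon^{-1}\det\bar\rho$, and $\dim\pi(\bar\rho)^{K_n}\asymp q^n$.
\item[(ii)] All its irreducible subrepresentations are supersingular.
\item[(iii)] If $F/\Q_p$ is unramified, its $\GL_2(\cO)$-socle contains every Serre weight attached to $\bar\rho$ in~\cite{BDJ}.
\end{enumerate}
Moreover, a CM type $\Sigma$ and a continuous character $\psi:E^\times\to\cO_L^\times$ give an admissible unitary Banach representation $\Pi_\Sigma(\psi)$ of $\GL_2(F)$ of dimension $d$, and the following hold.
\begin{enumerate}
\item[(iv)] If $\Ind\psi$ lifts $\bar\rho$, then $\overline{\Pi_\Sigma(\psi)}\otimes\Fb$ embeds in $\pi(\bar\rho)$, with equality if $E^1$ has no element of order $p$.
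\item[(v)] If $\psi=\psi_0\prod_{\sigma\in\Sigma}\sigma^{k_\sigma+1}$ with $\psi_0$ smooth and $k_\sigma\ge0$, then $\Pi_\Sigma(\psi)$ contains an $L$-form of
\[
\pi_{\mathrm{JL}}(\psi_0)\otimes|{\det}|^{-1/2}\otimes\bigotimes_{\sigma\in\Sigma}\Sym^{k_\sigma}(F^2\otimes_{F,\sigma}L),
\]
where $\pi_{\mathrm{JL}}(\psi_0)$ is the smooth representation attached to $\psi_0$ in~\cite[\S\S1, 4]{JL}.
\end{enumerate}
\end{theorem}

The next theorem shows that our norm is the one which occurs globally. Let $\mathsf E/\mathsf F$ be a CM extension of number fields with $\mathsf F\otimes\Q_p=F$ and $\mathsf E\otimes\Q_p=E$. Let $\mathsf V$ be a totally definite skew-hermitian $\mathsf E$-space with $\mathsf V\otimes\Q_p=V$, and let $\mathsf G=\mathrm U(\mathsf V)$. Fix an isomorphism $\C\cong\overline\Q_p$. The signs of $\mathsf V$ at infinity then determine a CM type $\Sigma$.

\begin{theorem}\label{global}
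Theta series define a closed $G$-equivariant embedding of $\Pi_\Sigma\widehat\otimes\C_p$ in a finite direct sum of copies of the space of continuous functions $\mathsf G(\mathsf F)\backslash\mathsf G(\mathbb A_{\mathsf F}^\infty)\to\C_p$.
\end{theorem}

Finally, the exponent of~\cite{BKMS} in type ${\sf C}_m$ is realized in characteristic $p$ when $d$ is even. The smallest proper parabolic induction grows like $q^{(2m-1)n}$.

\begin{theorem}\label{symplectic}
Assume that $d$ is even. Then $\Sp_{2m}(F)$ has a projective representation $\pi$ over $\Fb$, linear and smooth on a compact open subgroup, with $\dim\pi^{K_n}\asymp q^{mn}$. In particular $\Sp_{2m}(\cO)$ has an admissible smooth $\Fb$-representation with this growth.
\end{theorem}

\begin{remark}
We do not prove that $\pi(\bar\rho)$ is irreducible, that its socle has no weights besides those in (iii), or that it fills a Hecke eigenspace. The assumption $p\ne2$ enters in the definition of the Heisenberg group.
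\end{remark}

\begin{remark}
The representation $\pi(\bar\rho)$ is induced, from a subgroup of index two, from an eigenspace in the top local cohomology of the perfection of $\Fb[[y_1,\dots,y_d]]$. Such rings also underlie the multivariable $(\varphi,\cO^\times)$-modules of~\cite{BHHMS2}, and Fargues has proposed in lectures to build representations of the mirabolic subgroup from sheaves on the corresponding Banach--Colmez spaces. In our case it is the Stone-von Neumann theorem which extends the action beyond the Borel subgroup. The integral theta functions used for Theorem~\ref{global} were studied by Finis~\cite{Finis}.
\end{remark}

\section{Notations and preliminaries}
We write $k$ for the residue field of $L$. The letter $R$ denotes either $\cO_L$ or a subfield of $\Fb$, and $\Gamma(Z)$ is the ring of functions on a scheme or ind-scheme $Z$ over $R$.

All $p$-divisible groups $X$ over $R$ are assumed to be \emph{supersingular}, meaning that all slopes of the special fiber equal $1/2$. If $X$ has height $h$, then $X[p^a]$ has order $p^{ah}$ and $\Gamma(X)=\varprojlim\Gamma(X[p^a])$ is a power series ring in $h/2$ variables~\cite{Tate}. Over $\Fb$ any two such groups of height $h$ are isogenous, and $\End^0(X)=\End(X)[1/p]$ is a central simple $\Q_p$-algebra of degree $h$. This algebra contains every field of degree $h$, and each such field is its own centralizer.

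The Tate module $T=\varprojlim X[p^a]$ is a flat affine group scheme. We regard
\[
\VV=T[1/p]=\bigcup_a p^{-a}T
\]
as a functor on $R$-algebras. It depends only on the isogeny class of $X$. As fpqc sheaves, $p^{-a}T/p^bT=X[p^{a+b}]$ and $\VV/T=X$. Cartier duality and a quasi-isogeny $\lambda:X\to X^\vee$ give a pairing
\[
\la{\,}{\,}:\VV\times\VV\to\mu_{p^\infty}\subset\Gm .
\]
If $\lambda$ is an isogeny and $x,y\in T$, then $\la{p^{-a}x}{p^{-b}y}$ is the Cartier pairing of the images of $x$ and $\lambda y$ in $X[p^{a+b}]$ and $X^\vee[p^{a+b}]$. We call $X$ \emph{polarized} if $\lambda$ is an isomorphism and the pairing is alternating. In that case $p^aT$ and $p^{-a}T$ are the annihilators of each other.

\section{The Stone-von Neumann theorem}
For a commutative group functor $P$ with an alternating pairing, let $\cH(P)=\Gm\times P$ with the product
\[
(s,x)(t,y)=(st\la xy,\,x+y).
\]
We use the following form of the Stone-von Neumann theorem~\cite[Ch.~V, \S2]{MB}. Its consequences in this section are essentially contained in~\cite{Shin}.

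\begin{theorem}[Stone-von Neumann theorem]\label{SV}
Let $P$ be a finite flat commutative group scheme over $R$ of odd order $r^2$, with a perfect alternating pairing. Any two representations of $\cH(P)$ on free $R$-modules of rank $r$, on which $s\in\Gm$ acts by $s^{-1}$, are isomorphic. The isomorphism is unique up to $R^\times$.
\end{theorem}

Let $X$ be polarized, of height $h$. A \emph{Heisenberg module} for $X$ is an $R$-module $U$ with an action of the group functor $\cH(\VV)$ such that $s\in\Gm$ acts by $s^{-1}$, the submodule $U_a$ of $p^aT$-invariants is free of rank $p^{ah}$ for all large $a$, and $U=\bigcup U_a$.

\begin{lemma}\label{unique}
Any two Heisenberg modules for $X$ are isomorphic, uniquely up to $R^\times$.
\end{lemma}
\begin{proof}
Theorem~\ref{SV} for $P=p^{-a}T/p^aT$ gives isomorphisms $U_a\to U'_a$. The one at level $a+1$ restricts to a unit multiple of the one at level $a$, so they can be rescaled to be compatible.
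\end{proof}

We now construct the lattice model. Let $M=M(X)$ be the module of functions $\phi$ on $\VV$ such that
\begin{equation}\label{lattice}
\phi(x+y)=\la xy\phi(x)\qquad(y\in T),
\end{equation}
and let $M_a$ be the module of such functions on $p^{-a}T$. By descent along $\VV\to X$, these are the sections of a line bundle on $X$ and of its restriction to $X[p^a]$. Hence $M=\varprojlim M_a$ is free of rank one over $\Gamma(X)$, and $M_a=M\otimes_{\Gamma(X)}\Gamma(X[p^a])$. The Heisenberg group acts by $((s,w)\phi)(x)=s\la xw\phi(x+w)$. Put
\[
\omega_a=\Hom_R(M_a,R),\qquad \omega=\omega(X)=\bigcup_a\omega_a .
\]
The formation of $\omega$ commutes with base change, and $\omega(X\times X')=\omega(X)\otimes\omega(X')$.

\begin{lemma}\label{isogeny}
Let $g:X\to X'$ be a quasi-isogeny of polarized groups which preserves the pairings. Then $\omega(X)$, with the action transported by $g$, is a Heisenberg module for $X'$.
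\end{lemma}
\begin{proof}
For large $a$ the group $\Lambda=p^ag^{-1}T'$ lies in $T$, and its annihilator is $\Lambda^\perp=p^{-a}g^{-1}T'$. By~\eqref{lattice}, an element $w\in\Lambda$ acts on $M$ as multiplication by $\la{\,\cdot\,}{w}^2$. So the $\Lambda$-invariants in $\omega$ are dual to the restriction of the line bundle $M$ to $\Lambda^\perp/T=\ker(p^ag)$. This is a finite flat group scheme of order $p^{ah}$, because $g^\vee\lambda'g=\lambda$.
\end{proof}

Thus $\omega(X)$ is a Heisenberg module for $X$, with $p^aT$-invariants $\omega_a$. By the two lemmas, every self-quasi-isogeny $g$ preserving the pairing gives an automorphism $W(g)$ of $\omega$, unique up to $R^\times$, which conjugates the action of $w\in\VV$ to that of $gw$. So $W$ is a projective representation. If $g$ is an automorphism of $X$, we take $W(g)$ to be induced by $\phi\mapsto\phi\circ g^{-1}$. This \emph{natural action} is linear, it fixes $\omega_0$, and $g$ fixes $\omega_a$ if it is trivial on $X[p^{2a}]$.

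By Cartier duality $\Gamma(\VV/\Lambda^\perp)$ is the completed group algebra of $\Lambda$, and its action on $M$ by multiplication extends the action of $\Lambda$. Therefore, for any $g$ and all large $a$,
\begin{equation}\label{semilinear}
W(g)(\phi v)=(\phi\circ g^{-1})\,W(g)v\qquad\big(\phi\in\Gamma(\VV/p^{-a}T),\ v\in\omega\big).
\end{equation}

\section{Anisotropy in characteristic $p$}
If the norm of an element of $E$ is bounded, then so is the element. The following analogue for $\VV$ is the main step of the paper. It concerns non-reduced rings, since $\VV$ has no nonzero points over a field of characteristic $p$.

\begin{proposition}\label{aniso}
Let $R$ be a field, let $X$ have height $h$, and let $\lambda:X\to X^\vee$ be a quasi-isogeny. Let $E'\subset\End^0(X)$ be a field of degree $h$ with an automorphism $b\mapsto\bar b$ such that $\la{bx}y=\la x{\bar by}$. For a $\Z_p$-lattice $\mathfrak b\subset E'$, let $\cN\subset\VV$ be the closed subfunctor defined by
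\[
\la x{bx}=1\quad\text{for all }b\in\mathfrak b .
\]
Then $\cN\subset p^{-c}T$ for some $c\ge0$.
\end{proposition}

We first treat one class of rings. Let $C$ be a complete algebraically closed extension of $\Q_p$ and let $S=\cO_C/p$. By~\cite[Theorem~A and Theorem~5.1.4]{SW} there is a fully faithful $\Q_p$-linear functor from $p$-divisible groups over $S$ up to isogeny to vector bundles on the Fargues--Fontaine curve $\mathcal X$, and it takes height to rank. For every finite extension $E'/\Q_p$, the scheme $\mathcal X\otimes_{\Q_p}E'$ is again such a curve; in particular it is connected, regular and Noetherian of dimension one~\cite[\S6.5]{FF}.

\begin{lemma}\label{curve}
In the setting of Proposition~\ref{aniso}, suppose that $S=\cO_C/p$ is an $R$-algebra and that $w\in\VV(S)$ satisfies $\la w{bw}=1$ for all $b\in E'$. Then $w=0$.
\end{lemma}
\begin{proof}
Let $P$ be the \'etale $p$-divisible group $E'/\cO_{E'}$ over $S$. The map $b\mapsto bw$ defines an $E'$-linear morphism $\alpha:P\to X_S$ in the isogeny category. Give $P^\vee$ the $E'$-action for which $\alpha^\vee\lambda:X_S\to P^\vee$ is linear. The composite $\alpha^\vee\lambda\alpha$ corresponds to the pairing $(b,b')\mapsto\la{bw}{b'w}=\la w{\bar bb'w}$ on $E'$, so it is zero.

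Each of $P$, $X_S$ and $P^\vee$ has height $h$ and an action of $E'$, and hence gives a line bundle on $\mathcal X\otimes E'$. Nonzero maps of line bundles on an integral scheme have a nonzero composite. So $\alpha$ or $\alpha^\vee$ vanishes, and $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{aniso}]
We may extend scalars to $\Fb$, change $X$ by an isogeny and shrink $\mathfrak b$. So let $X$ be the $r$-th power, $r=h/2$, of the formal group of an elliptic curve over $\mathbb F_p$ whose Frobenius has square $-p$. Then
\[
\Gamma(X)=\Fb[[x_1,\dots,x_r]],\qquad [-p]^*x_i=x_i^{p^2},
\]
and $X[p^a]$ is defined by the elements $x_i^{p^{2a}}$. Assume that $\lambda b$ is a homomorphism $X\to X^\vee$ for all $b\in\mathfrak b$. It commutes with $-p$, so it is defined over $\mathbb F_{p^2}$.

The scheme $\cN\cap p^{-a}T$ is the inverse image of a closed subscheme $\cN_a$ of $p^{-a}T/p^aT=X[p^{2a}]$. Let $\n_a\subset\Gamma(X)$ be its ideal. We have $\cN_{a+1}\cap X[p^{2a+1}]=[-p]^{-1}\cN_a$. As $\n_a$ is generated by series with coefficients in $\mathbb F_{p^2}$, this says that
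\begin{equation}\label{selfsimilar}
\n_{a+1}+\big(x_1^{p^{4a+2}},\dots,x_r^{p^{4a+2}}\big)=\big(\phi^{p^2}:\phi\in\n_a\big).
\end{equation}
Let $\m$ be the maximal ideal of $\Gamma(X)$, and let $\mathcal V$ be the set of valuations $\nu:\Gamma(X)\to[0,\infty]$ with $\nu(\m)=1$; we allow $\nu(\phi)=\infty$ for $\phi\ne0$. This set is compact for pointwise convergence. Put
\[
\mathcal V_a=\{\nu\in\mathcal V:\nu(\n_a)<p^{4a}\}.
\]
By~\eqref{selfsimilar}, $\nu(\n_{a+1})=p^2\nu(\n_a)$ for $\nu\in\mathcal V_a$. Hence the $\mathcal V_a$ form an increasing sequence of open sets.

We claim that they cover $\mathcal V$. Suppose that $\nu$ lies in none of them. It comes from a point $u=(u_1,\dots,u_r)$ with coordinates in a complete algebraically closed valued field $\mathcal K$ of characteristic $p$. Choose $t\in\mathcal K$ of valuation $1$. Then $S=\cO_{\mathcal K}/t$ is isomorphic to $\cO_C/p$ for an untilt $C$ of $\mathcal K$. By assumption $u$ is a point of $\cN_a$ modulo $t^{p^{4a}}$. Since $\cN_a$ is defined over $\mathbb F_{p^2}$, the point $u^{1/p^{4a}}$ lies in $\cN_a(S)\subset X[p^{2a}](S)$. These points are compatible under $[p^2]$, so they define $w\in T(S)$, and $w\neq0$ because $u^{1/p^4}\not\equiv0\pmod t$. Now $p^{-a}w\in\cN(S)$ for all $a$, that is, $\la w{bw}=1$ for all $b\in\bigcup p^{-2a}\mathfrak b=E'$. This contradicts Lemma~\ref{curve}.

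By compactness $\mathcal V=\mathcal V_{a_0}$ for some $a_0$. Thus $\nu(\n_a)<p^{2a+2a_0}$ for all $\nu\in\mathcal V$ and $a\ge a_0$. By the valuative criterion~\cite[\S6.8]{HS}, $\m^{p^{2a+2a_0}}$ lies in the integral closure of $\n_a$. The Brian\c con--Skoda theorem~\cite[Ch.~13]{HS} states that in a regular local ring of dimension $r$ the integral closure of $I^r$ is contained in $I$. Therefore $\m^{rp^{2a+2a_0}}\subset\n_a$. If $p^{2c}\ge rp^{2a_0}$, we obtain $\cN_a\subset X[p^{a+c}]=p^{-c}T/p^aT$ for all large $a$, as required.
\end{proof}

\section{Restriction to a compact torus}
Let $X$ be polarized of height $h$. Let $E'\subset\End^0(X)$ be a field of degree $h$ on which adjunction for the pairing induces a nontrivial involution $b\mapsto\bar b$. For $a\ge1$ put
\[
\mathfrak d=\{b\in E'\cap\End(X):\bar b=-b\},\qquad D(a)=\exp(p^a\mathfrak d)\cong\Z_p^{h/2}.
\]
The group $D(a)$ consists of automorphisms of $X$ which preserve the pairing, so it acts naturally on $M$ and $\omega$.

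\begin{proposition}\label{torus}
For large $a$, the module $M$ is finite free over $R[[D(2a)]]$. If $R$ is a field, there is a constant $c$ such that $\omega^{D(2a)}\subset\omega_{a+c}$ for all $a>c$.
\end{proposition}
\begin{proof}
Suppose first that $R$ is a field. If $\bar b=b$, then $\la x{bx}=\la{bx}x=\la x{bx}^{-1}$, so $\la x{bx}=1$. Proposition~\ref{aniso} therefore shows that the subfunctor $\cN$ defined by $\la x{bx}=1$ for $b\in\mathfrak d$ lies in some $p^{-c}T$. It follows that $\cN$ is stable under translation by $p^cT$.

Let $j\ge c$ be positive and let $z=\exp(p^{2j}b)$ with $b\in\mathfrak d$. For $x\in p^{-2j}T$, the point $zx-x$ lies in $T$ and is congruent to $p^{2j}bx$ modulo $p^{2j}T$. By~\eqref{lattice},
\[
\phi(zx)=\la{p^jx}{bp^jx}\,\phi(x)\qquad(\phi\in M_{2j}).
\]
So $\omega_{2j}^{D(2j)}$ is dual to the restriction of the line bundle $M$ to the subscheme $p^{-j}\cN/T$ of $X[p^{j+c}]$. This gives
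\begin{equation}\label{count}
\omega_{2j}^{D(2j)}\subset\omega_{j+c},\qquad \dim\omega_{2j}^{D(2j)}=p^{(j-c)h}\deg(\cN/p^cT).
\end{equation}
Now let $a>c$ and $v\in\omega^{D(2a)}$. Take the least $j\ge a$ with $v\in\omega_{2j}$. If $j>a$, then $v\in\omega_{j+c}\subset\omega_{2j-2}$, a contradiction. Hence $\omega^{D(2a)}=\omega_{2a}^{D(2a)}\subset\omega_{a+c}$.

By the topological Nakayama lemma there is a surjection $R[[D(2a)]]^s\to M$ with $s=\dim\omega^{D(2a)}$. The index of $D(2j)$ in $D(2a)$ is $p^{(j-a)h}$. By~\eqref{count}, the surjection is bijective on $D(2j)$-coinvariants for all $j\ge a$, so it is an isomorphism.

If $R=\cO_L$, lift a basis of $M\otimes k$. The lifts generate $M$, and they satisfy no relation because $M$ has no $p$-torsion.
\end{proof}

The module $M$ is then also free over $R[[D]]$ for any group $D\cong\Z_p^{h/2}$ of automorphisms of the polarized group $X$ in which $D(2a)$ is open. Indeed, it has maximal depth over this regular local ring.

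Next let $X=X_1\times\dots\times X_m$, where each $X_i$ is as above and $R$ is a field. Write $D(a)$ for the product of the corresponding groups. Let $G'$ be a group of quasi-isogenies of $X$ which preserve the pairing, containing $D(a)$ for large $a$, and put $G'(a)=G'\cap(1+p^a\End X)$. Since $\omega=\bigotimes\omega(X_i)$, for large $a$ we have
\begin{equation}\label{sandwich}
\omega_a\subset\omega^{G'(2a)}\subset\omega^{D(2a)}\subset\omega_{a+c}\subset\omega^{G'(2a+2c)}.
\end{equation}

\section{Proofs of Theorems~\ref{unitary} and~\ref{symplectic}}\label{secunitary}
By~\cite[\S3.7]{CCO} there is a $p$-divisible group $Y$ over $\cO_L$ of height $2d$, with an action of $\cO_E$, such that $E$ acts on $\Lie Y\otimes L$ through the embeddings in $\Sigma$. It is unique up to an unramified twist. Its special fiber is isoclinic of dimension $d$, hence supersingular.

Let $\eta$ be the $\cO_E^\times$-valued Galois character on the Tate module of $Y$. The dual of $Y$, with the conjugate action, also has type $\Sigma$. So $\eta\bar\eta$ is the cyclotomic character times an unramified character with values in $\cO^\times$. Every unit of $\cO$ is a norm from $\cO_E$, and after a twist we may assume that $\eta\bar\eta$ is cyclotomic.

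Put $X=Y\otimes_{\cO_E}V_0$ and fix a generator of $\Z_p(1)$. By Tate's full faithfulness theorem~\cite{Tate}, the alternating form on $V_0$ makes $X$ polarized, and $G$ acts by quasi-isogenies preserving the pairing. We have $\Lie X\otimes L=\bigoplus_{\sigma\in\Sigma}V_\sigma$. Different choices of $Y$ or of the generator give equivariantly isomorphic polarized groups over $\cO_{\C_p}$, again because units are norms.

Over $\overline L$ the module $\omega=\omega(X)$ becomes the usual lattice model of the Weil representation attached to $V$. On it the projective action of $G$ lifts to a unique smooth linear action for which the stabilizer $K$ of $V_0$ acts naturally; see~\cite[Chs.~2, 3]{MVW} and~\cite[\S3]{GR}. From now on $W$ denotes this action. It preserves $\omega$, since $G=[G,G]K$ and commutators do not depend on the scalars chosen in the projective representation. We define
\[
\omega_L=\omega[1/p],\qquad \Pi_\Sigma=\big(\varprojlim\omega/p^n\omega\big)[1/p]=\Hom_{\mathrm{cont}}(M,L).
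\]
This is a unitary representation of $G$, and $\overline\Pi_\Sigma=\omega(X_k)$.

\begin{proof}[Proof of Theorem~\ref{unitary}]
(i) An orthogonal basis of $V_0$ decomposes $X$ as a product of $m$ polarized copies of $Y$. Apply~\eqref{sandwich} to $X_k$ and $G'=G$. Here $G(2a)=K_n$, where $\mathfrak p^n=p^{2a}\cO$, and $\dim\omega_a=p^{2amd}=q^{mn}$.

(ii) Write $E^1=\mu\times D$ with $\mu$ finite and $D\cong\Z_p^d$. In the diagonal torus write $D^m=D\times D'$, where the first factor is central and $D'\cong\Z_p^{(m-1)d}$. By Proposition~\ref{torus}, $M$ is finite free over $\cO_L[[D^m]]$. For large $a$ the central group $\mu$ has a free orbit on $X[p^a](\overline L)$, so all its characters occur in $M_a\otimes\overline L$. Each $\mu$-isotypic part of $M[1/p]$ is therefore a nonzero finite projective module over the domain $\cO_L[[D^m]][1/p]$.

The unit ball of the $\chi$-eigenspace is dual to the largest $p$-torsion-free quotient $N$ of $M$ on which $E^1$ acts by $\chi^{-1}$. By the preceding paragraph $N$ is finitely generated of positive rank over $\cO_L[[D']]$. Hence $N\otimes k$ is finitely generated of positive rank over $k[[D']]$, and $D$ acts trivially on it. Its coinvariants under $D(2a)$ thus have dimension $\asymp p^{2a(m-1)d}$. The reduction of the eigenspace is a subrepresentation of $\omega(X_k)$, so (ii) follows from~\eqref{sandwich}.

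(iii) Let $I_a$ be the augmentation ideal of $\Gamma(\VV/p^{-a}T)\subset\Gamma(X)$. Let $\Pi^{(r)}\subset\Pi_\Sigma$ be the space of vectors killed by $I_a^{r+1}$ for some $a$. It is $G$-stable by~\eqref{semilinear}, and $\Pi^{(0)}=\omega_L$. After inverting $p$, all the modules $I_a/I_a^2$ are identified with the dual of $\Lie X\otimes L$. Since $M$ is finite free over $\Gamma(\VV/p^{-a}T)$, the action of $I_a^r/I_a^{r+1}$ gives an isomorphism
\[
\Pi^{(r)}/\Pi^{(r-1)}\cong\omega_L\otimes\Sym^r(\Lie X\otimes L)=\bigoplus_{\sum k_\sigma=r}\omega_L\otimes\bigotimes_{\sigma\in\Sigma}\Sym^{k_\sigma}V_\sigma ,
\]
and it is $G$-equivariant by~\eqref{semilinear}. The center $E^1$ acts locally finitely on $\Pi^{(r)}$. Its Lie algebra acts on the summand indexed by $(k_\sigma)$ through $\sum k_\sigma\sigma$, and these characters are distinct. So the filtration splits.
\end{proof}

\begin{remark}\label{modp}
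Let $\bar\chi$ be the reduction of $\chi$. The $\bar\chi$-eigenspace of $\omega(X_k)$ contains the reduction of the $\chi$-eigenspace of $\Pi_\Sigma$. It is contained in $\omega(X_k)^D$, whose dual is finite free over $k[[D']]$. So it also has dimension $(m-1)d$. If $p\nmid|\mu|$, then $M$ is projective over $\cO_L[[E^1]]$ and the first inclusion is an equality.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{symplectic}]
As $d$ is even, there is a supersingular group $Y_0$ of height $d$ over $\Fb$. Embed $F$ in $\End^0(Y_0)$. By the Skolem--Noether theorem there is an $F$-linear quasi-isogeny $Y_0\to Y_0^\vee$. Its pairing $\beta$ satisfies $\beta(bx,y)=\beta(x,by)$ for $b\in F$. Since $F$ is its own centralizer, $\beta(y,x)=\beta(ux,y)$ for some $u\in F$ with $u^2=1$. If $u=-1$, then $\beta(x,bx)=1$ identically, which contradicts Proposition~\ref{aniso}. So $\beta$ is symmetric.

Let $X_1=Y_0\times Y_0^\vee$ with its standard polarization. Its functor $\VV$ is the square of that of $Y_0$, with the pairing $\beta(x,y')\beta(x',y)^{-1}$. Hence $M_2(F)\subset\End^0(X_1)$, adjunction restricts to the adjugate of matrices, and $\Sp_{2m}(F)$ acts on $X=X_1^m$ preserving the pairing. The subfield $E\subset M_2(F)$ has degree equal to the height of $X_1$, and the adjugate restricts to its conjugation. So~\eqref{sandwich} applies to $G'=\Sp_{2m}(F)$.

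Up to a bounded shift of level, $G'(2a)$ is the principal congruence subgroup of level $p^{2a}$. Thus $\pi=\omega(X)$ has the stated growth. Induction from a compact open subgroup to $\Sp_{2m}(\cO)$ changes the dimensions by a constant factor, which proves the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{gl2}}\label{secgl2}
Let $m=2$ and choose an isotropic basis $e_1,e_2$ of $V_0$ with $(e_1,e_2)\in F$. Let $v_E$ be the normalized valuation of $E$. The character
\[
\varepsilon_\Sigma(z)=(-q)^{-v_E(z)}\prod_{\sigma\in\Sigma}\sigma(z)
\]
of $E^\times$ takes values in $\cO_L^\times$. On $F^\times$ it is $\varepsilon$ times the quadratic character of $E/F$. Put
\[
\mathcal G=\{(g,z)\in\GL_2(F)\times E^\times:\det g=z\bar z\},\qquad W'(g,z)=\varepsilon_\Sigma(z)^{-1}W(z^{-1}g).
\]
This makes sense because $z^{-1}g\in G$. The projection of $\mathcal G$ to $\GL_2(F)$ has kernel $E^1$, and its image $\GL_2(F)^+$ has index two. For a character $\psi$ of $E^\times$, viewed as a character of $\mathcal G$, define
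\begin{equation}\label{definition}
\Pi_\Sigma(\psi)=\Ind_{\GL_2(F)^+}^{\GL_2(F)}(\Pi_\Sigma\otimes\psi)^{E^1},
\end{equation}
where $\mathcal G$ acts on $\Pi_\Sigma$ by $W'$. For a smooth character $\bar\psi:E^\times\to\Fb^\times$, define $\pi_\Sigma(\bar\psi)$ in the same way from $\omega\otimes\Fb$. If $\bar\rho=\Ind\bar\psi$, we set $\pi(\bar\rho)=\pi_\Sigma(\bar\psi)$. Lemma~\ref{independent} below shows that this is well defined.

We need a Schr\"odinger model in characteristic $p$, so we work over $\Fb$ until the final proof. Let $T_Y\subset\YY$ be the functors attached to $Y$. Then $\VV=\YY e_1\oplus\YY e_2$. The pairing $\beta(y,y')=\la{ye_1}{y'e_2}$ is symmetric, and $\beta(by,y')=\beta(y,\bar by')$ for $b\in E$. For $j\in\Z$ let
\[
A_j=\Gamma(\YY/p^jT_Y),\qquad A=\bigcup_jA_j,\qquad H=\varinjlim_j H^d_{\m_j}(A_j),
\]
where $\m_j$ is the maximal ideal of $A_j$. Each $A_j$ is a power series ring in $d$ variables, $A_{j+1}$ is finite free over $A_j$, and $\m_j\subset\m_{j+1}^2$. We have $A/\m_jA=\Gamma(p^jT_Y)$ and $H=H^d_{\m_j}(A_j)\otimes_{A_j}A$. Recall that for a system of parameters $u_1,\dots,u_d$ of $A_j$, the part of $H^d_{\m_j}(A_j)$ killed by all $u_i$ is free of rank one over $A_j/(u_1,\dots,u_d)$, generated by the class $[1/u_1\cdots u_d]$.

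Every element of $H$ is killed by some $\m_j$, so functions on $\YY$ act on $H$ by multiplication. The group $p^jT_Y$ acts $A_j$-linearly on $A$ by translation, so $\YY$ acts on $H$. An element $t\in E^\times$ acts on $H$ by the operator $t_*$ induced by $\phi(y)\mapsto\phi(t^{-1}y)$. Write $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$.

\begin{lemma}\label{schrodinger}
There is an isomorphism $\omega\otimes\Fb\cong H$ under which $W(n(b))$ is multiplication by $\beta(by,y)^{-1}$ and $W(\diag(\bar t^{-1},t))$ is a scalar multiple of $t_*$. For $z\in\cO_E^\times$,
\begin{equation}\label{normalized}
W'\big(\diag(z\bar z,1),z\big)=(z^{-1})_* .
\end{equation}
\end{lemma}
\begin{proof}
Let $ue_2$ act on $H$ by the translation $\phi(y)\mapsto\phi(y-u)$, and let $ue_1$ act by multiplication by $\beta(u,y)^{-2}$. This defines an action of $\cH(\VV)$ in which $s\in\Gm$ acts by $s^{-1}$. The invariants of $p^aT_Ye_1$ are the elements killed by $\m_{-a}$. They form a free module of rank one over $\Gamma(p^{-a}T_Y)$, with a generator fixed by $p^{-a}T_Ye_2$. So the $p^aT$-invariants are isomorphic to $\Gamma(Y[p^{2a}])$, and $H$ is a Heisenberg module. Lemma~\ref{unique} gives the isomorphism.

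Substitution shows that the two stated operators conjugate the action of $\VV$ as $n(b)$ and $\diag(\bar t^{-1},t)$ do. They therefore agree with $W$ up to scalars. For $n(b)$ the scalars form a smooth character $F\to\Fb^\times$, which is trivial. For a unit $t$, the operator $W(\diag(\bar t^{-1},t))$ fixes the line $\omega_0$. This line is spanned by $[1/y_1\cdots y_d]$, where the $y_i$ are coordinates on $Y$. On it $t_*$ acts by $\det(t\mid\Lie Y)=\prod_{\sigma\in\Sigma}\sigma(t)$. Taking $t=z^{-1}$ gives~\eqref{normalized}.
\end{proof}

\begin{lemma}\label{independent}
Up to isomorphism, $\pi_\Sigma(\bar\psi)$ is independent of $\Sigma$ and of $Y$, and it does not change if $\bar\psi$ is composed with the conjugation of $E$.
\end{lemma}
\begin{proof}
Let $Y_1,Y_2$ be two choices, of types $\Sigma_1,\Sigma_2$. Over $\Fb$ the Skolem--Noether theorem gives an $E$-linear quasi-isogeny $\gamma:Y_1\to Y_2$. Then $\beta_2(\gamma y,\gamma y')=\beta_1(uy,y')$ for some $u\in E^\times$, and $u\in F^\times$ by symmetry. Put $\delta=\diag(u^{-1},1)$. The quasi-isogeny $\gamma\delta:X_1\to X_2$ preserves the pairings, and $\gamma$ induces a compatible isomorphism $H_1\to H_2$ of Heisenberg modules which commutes with all $t_*$.

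Under this isomorphism $W_1'(g,z)$ and $W_2'(\delta g\delta^{-1},z)$ differ by a character of $\mathcal G$. The character is trivial on the perfect group $\SL_2(F)$, and on the elements in~\eqref{normalized}. It is trivial on $(a,a)$ for $a\in F^\times$, because $\varepsilon_\Sigma|_{F^\times}$ does not depend on $\Sigma$. These elements generate $\mathcal G$. The two representations of $\GL_2(F)^+$ are thus conjugate under $\delta$, and their inductions are isomorphic.

Finally, conjugating the action of $E$ on $Y$ replaces $\Sigma$ and $\bar\psi$ by their conjugates, and it leaves $\beta$ and the representation unchanged.
\end{proof}

Let $N_0=n(\cO)$ and $\tau=\diag(p,p^{-1})$. Define an operator on $H^{N_0}$ by
\[
Uv=\sum_{x\in N_0/\tau N_0\tau^{-1}}W(x\tau)v .
\]
Let $\Delta\subset E^1$ be the group of roots of unity of order dividing $q+1$.

\begin{proposition}\label{nilpotent}
The group $\SL_2(F)$ fixes no nonzero vector of $H$. If $v\in H^{N_0}$ and the operators $z_*$, $z\in\Delta$, act on $v$ by a nontrivial character, then $U^jv=0$ for large $j$.
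\end{proposition}
\begin{proof}
Let $b_1,\dots,b_d$ be a $\Z_p$-basis of $\cO$. If $\bar b=-b$, then $\beta(by,y)=1$ by symmetry. By Proposition~\ref{aniso}, the equations $\beta(b_iy,y)=1$ therefore define a subfunctor of $p^{-c}T_Y$ for some $c$. Hence
\begin{equation}\label{support}
\m_{-c}H^{N_0}=0 .
\end{equation}
The operator $W(\tau)$ is semilinear for $\phi(y)\mapsto\phi(py)$, which maps $\m_j$ onto $\m_{j-1}$. So a vector fixed by $\SL_2(F)$ is killed by every $\m_j$. But by flatness the annihilator in $A_{j+1}$ of a nonzero element of $H^d_{\m_j}(A_j)$ lies in $\m_jA_{j+1}\subset\m_{j+1}^2$. This proves the first assertion.

Now choose $a>c$ such that $v\in H^d_{\m_a}(A_a)$. On $p^{-a}T_Y$ the functions $\beta(b_iy,y)-1$ are periodic under $p^aT_Y$, so they lie in $A_a/\m_{-a}A_a$. They are $\Delta$-invariant, and we lift them to $\Delta$-invariant elements $u_i\in A_a$. By the choice of $c$,
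\[
\m_{-c}A_a\subset(u_1,\dots,u_d)+\m_{-a}A_a .
\]
As $\m_{-a}\subset\m_{-c}^2$, Nakayama's lemma gives $\m_{-c}A_a\subset(u_1,\dots,u_d)$. Thus the $u_i$ are a system of parameters, and the $N_0$-invariants of $H^d_{\m_a}(A_a)$ are generated over $A_a$ by $v_0=[1/u_1\cdots u_d]$.

The class $v_0$ is fixed by all $z_*$, $z\in\Delta$. Since $p\nmid|\Delta|$, we can write $v=\phi v_0$, where $\Delta$ acts on $\phi\in A_a$ by a nontrivial character. Then $\phi\in\m_a$. We get $U^jv=\phi(p^jy)\,U^jv_0$ with $\phi(p^jy)\in\m_{a-j}$, and this vanishes for $j\ge a+c$ by~\eqref{support}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gl2}]
By~\eqref{definition} the central character of $\Pi_\Sigma(\psi)$ is $(\psi\varepsilon_\Sigma^{-1})|_{F^\times}=\varepsilon^{-1}\det\Ind\psi$, and likewise mod $p$. For $n\ge1$, the groups $K_n$ of $G$ and of $\GL_2(F)$ are both products of $K_n\cap\SL_2(F)$ with a central pro-$p$ group. So Theorem~\ref{unitary}(ii) and Remark~\ref{modp} give (i) and (iv), together with the admissibility and dimension of $\Pi_\Sigma(\psi)$.

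(ii) As $\bar\rho$ is irreducible, $\bar\psi$ differs from its conjugate, so it is nontrivial on $E^1$ and hence on $\Delta$. By~\eqref{normalized}, the space $H'=(H\otimes\bar\psi)^{E^1}$ consists of the $v$ with $z_*v=\bar\psi(z)v$ for $z\in E^1$. By Proposition~\ref{nilpotent}, $U$ is locally nilpotent on $(H')^{N_0}$.

Let $\pi_0\subset\pi(\bar\rho)$ be irreducible and not supersingular. By~\cite{BL} it is a character, a twist of the Steinberg representation, or a principal series. The first case is excluded by Proposition~\ref{nilpotent}. In the other two, the functions supported on the open Bruhat cell form a subspace $\mathcal C\cong C_c^\infty(F)$ of $\pi_0$ which is stable under the Borel subgroup $B$. The characteristic function of $\cO$ generates $\mathcal C$ under $n(F)$ and $\tau$, and it is an eigenvector of $U$ with nonzero eigenvalue. So evaluation at the identity, $\pi(\bar\rho)\to H'$, kills $\mathcal C$. Since $\mathcal C$ is $B$-stable and $\GL_2(F)=\GL_2(F)^+B$, we get $\mathcal C=0$, a contradiction.

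(iii) The weights of~\cite[\S3.1]{BDJ} are the representations $(\xi\circ\det)\otimes\bigotimes_{\sigma\in\Sigma}\Sym^{k_\sigma}$, where $\Sigma$ is a CM type, $0\le k_\sigma\le p-1$, $\xi$ is a character of $\cO^\times$, and
\[
\bar\psi(z)=\xi(z\bar z)\prod_{\sigma\in\Sigma}\sigma(z)^{k_\sigma+1}\qquad(z\in\cO_E^\times).
\]
By Lemma~\ref{independent} we may compute $\pi(\bar\rho)$ with this $\Sigma$. By Theorem~\ref{unitary}(iii), $\Pi_\Sigma$ contains the $K$-representation $\omega_0\otimes\bigotimes\Sym^{k_\sigma}V_\sigma$. Its reduction is irreducible, so that reduction embeds in $\omega\otimes\Fb$. The center acts on the image by $\bar\psi\varepsilon_\Sigma^{-1}$, so the image lies in $H'$. By~\eqref{definition}, $\GL_2(\cO)$ acts on it through the given weight.

(v) By Theorem~\ref{unitary}(iii), $\Pi_\Sigma(\psi)$ contains the tensor product of $\bigotimes\Sym^{k_\sigma}$ with the representation induced from the $\psi_0|_{E^1}$-eigenspace of $\omega_L$. On this eigenspace $g\in\GL_2(F)^+$ acts by $\psi_0(z)(-q)^{v_E(z)}W(z^{-1}g)$. In the classical Schr\"odinger model, $W(\diag(\bar t^{-1},t))\phi(y)=(-q)^{v_E(t)}\phi(t^{-1}y)$. So $\diag(z\bar z,1)$ acts by $\phi(y)\mapsto\psi_0(z)\phi(zy)$. This is the action which defines $\pi_{\mathrm{JL}}(\psi_0|\cdot|_E^{-1/2})=\pi_{\mathrm{JL}}(\psi_0)\otimes|{\det}|^{-1/2}$ in~\cite[\S1]{JL}.
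\end{proof}

\section{Proof of Theorem~\ref{global}}
The adelic Weil representation is a representation of $\mathsf G(\mathbb A_{\mathsf F})$ with a $\mathsf G(\mathsf F)$-invariant theta functional $\Theta$~\cite[\S3]{GR}. After a twist by an automorphic character of the determinant, we may assume that the Gaussian $\phi_\infty$ is fixed by $\mathsf G(\mathsf F\otimes\mathbb R)$ and that the component at $p$ is $\omega_L\otimes\overline\Q_p$. Let $\omega^p$ be the component away from $p$ and $\infty$. Each $\phi\in\omega^p$ defines a $G$-equivariant map
\[
\theta_\phi:\omega_L\otimes\overline\Q_p\to C^\infty\big(\mathsf G(\mathsf F)\backslash\mathsf G(\mathbb A_{\mathsf F}^\infty),\overline\Q_p\big),\qquad
\theta_\phi(v)(g)=\Theta\big(\phi_\infty\otimes g(v\otimes\phi)\big).
\]
It suffices to show that every $\theta_\phi$ is bounded for the supremum norm, and that $\|v\|\le\max_i\|\theta_{\phi_i}(v)\|$ for suitable $\phi_1,\dots,\phi_s$.

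Choose a self-dual $\Z$-lattice $\Lambda\subset\mathsf V$ with completion $V_0$. The type $\Sigma$ gives the complex structure on $\mathsf V\otimes\mathbb R$ for which the alternating form is a Riemann form. So $\mathsf A=(\mathsf V\otimes\mathbb R)/\Lambda$ is a principally polarized abelian variety with complex multiplication. For large $L$ it extends to an abelian scheme over $\cO_L$, with a symmetric line bundle $\mathcal L$ defining the polarization. Since $\End_{\mathsf E}(\mathsf V)$ acts on $\mathsf A$ up to isogeny, we may take $X=\mathsf A[p^\infty]$ in Section~\ref{secunitary}, with any unit multiple of its polarization.

The module $B_a=H^0(\mathsf A,[p^a]^*\mathcal L)$ is free of rank $p^{2amd}$, and its formation commutes with base change. The theta group of $[p^a]^*\mathcal L$ acts on it, and this group is a central extension of $X[p^{2a}]$ by $\Gm$. Let $\iota$ be the involution induced by $[-1]$. Sending $x$ to $\gamma\,\iota(\gamma)^{-1}$, for any lift $\gamma$ of $x/2$, defines a section. For a suitable unit multiple of the polarization, it identifies the theta group with $\cH(X[p^{2a}])$ in such a way that $s\in\Gm$ acts by $s^{-1}$. These sections are compatible with descent along $[p]$. Hence $\varinjlim B_a$ is a Heisenberg module, and Lemma~\ref{unique} gives $B_a\cong\omega_a$.

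Let $P$ be a torsion point of $\mathsf A$ of order prime to $p$, and let $p^{-a}P$ be its unique $p^a$-th root of the same order. Fix an integral generator of the fiber of $\mathcal L$ at $P$. Evaluation of $B_a$ at $p^{-a}P$ defines a functional $\ell_P:\omega\to\overline\Z_p$. Over $\C$, the space $\varinjlim_N H^0(\mathsf A,[N]^*\mathcal L)$ is the irreducible representation of the finite adelic Heisenberg group, and $\Theta(\phi_\infty\otimes\,\cdot\,)$ is evaluation at the origin~\cite[\S\S3--5]{Mumford}. The subspace with $N$ a power of $p$ is $(\omega_L\otimes\overline\Q_p)\otimes\phi_0$ for some $\phi_0\in\omega^p$. Therefore
\[
\ell_P(v)=\theta_{\phi_P}(v)(1),
\]
where $\phi_P$ is a nonzero multiple of the Heisenberg translate of $\phi_0$ corresponding to $P$.

These translates span $\omega^p$. So $v\mapsto\theta_\phi(v)(1)$ is bounded for every $\phi$. The norm is $G$-invariant, and $\mathsf G(\mathbb A_{\mathsf F}^\infty)$ is a finite union of double cosets under $\mathsf G(\mathsf F)$ and the product of $G$ with the stabilizer of $\phi$. Hence every $\theta_\phi$ is bounded.

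The torsion points of order prime to $p$ are Zariski dense in $\mathsf A\otimes\Fb$. So the reductions $\bar\ell_P$ have no common kernel on $\pi=\omega\otimes\Fb$. By Theorem~\ref{unitary}(i) the space $\pi^{K_1}$ has finite dimension, and we choose $P_1,\dots,P_s$ such that the $\bar\ell_{P_i}$ have no common kernel on it. The vectors $v\in\pi$ with $\bar\ell_{P_i}(gv)=0$ for all $i$ and all $g\in G$ form a subrepresentation without nonzero $K_1$-invariants. As $K_1$ is pro-$p$, this subrepresentation is zero. Consequently
\[
\|v\|=\max_i\,\sup_{g\in G}|\ell_{P_i}(gv)|\le\max_i\|\theta_{\phi_{P_i}}(v)\|\qquad(v\in\omega_L\otimes\overline\Q_p),
\]
which completes the proof. \qed

\end{document}
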